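\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erf}{erf}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Hh}{H_{\mathrm{hi}}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\begin{document}

\title{The limit profile for traces of powers\\ of a random unitary matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rains found the eigenvalue distribution of each power of a random $n\times n$
unitary matrix $U$. We study many powers at once. Sarnak asked how far
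$(\Tr U,\dots,\Tr U^m)$ is from a Gaussian vector in total variation. We
determine this distance up to $o(1)$, uniformly in $m$, for $U(n)$ and $SU(n)$.
It is an explicit function of $n\rho(1+n/m)$, where $\rho$ is Dickman's
function, and it rises from $0$ to $1$ in a window of width
$n\log\log n/\log^2n$. Inside the window we find the density of the traces
itself. It is the Gaussian density tilted by a single statistic, which also
determines the conditional law of $\det U$.
\end{abstract}

Rains \cite{Rains} showed that the eigenvalues of the $k$th power of a
Haar-distributed $U\in U(n)$ are distributed as those of $k$ independent unitary
matrices of size about $n/k$. This describes the powers one at a time. For
several powers together, the basic fact is due to Diaconis and Shahshahani
\cite{DS}: the traces $p_k=\Tr U^k$ converge to independent centered complex
Gaussians of variance $k$. Write $\gamma$ for this Gaussian law. Sarnak asked
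(see \cite{JL}) for the total variation distance $d(n,m)$ between the law of
$(p_1,\dots,p_m)$ and $\gamma$ when $m$ grows with $n$. Extending \cite{J},
Johansson and Lambert \cite{JL} proved that it is super-exponentially small for
$m$ almost up to $\sqrt n$. They obtained Wasserstein convergence for
$m=o(n^{2/3})$, and left open where the approximation fails. Sharp results for a
single trace appear in \cite{CJL,Irfan}.

We determine the distance up to $o(1)$ for every $m$. Let $\rho$ be Dickman's
function, let $I_0$ be the modified Bessel function, and put
$\sigma^2=n\rho(1+n/m)$. Then, uniformly in $m$,
\begin{align*}
d_{SU}(n,m)&=\erf(\sigma/2)+o(1),\\
d_{U}(n,m)&=\frac12\int_0^\infty
 \bigl|e^{-\sigma^2}I_0(2\sigma\sqrt t)-1\bigr|e^{-t}\,dt+o(1).
\end{align*}
Both formulas come from a description of the law of the traces. Define
\[
Z=e^{\sum_{k\le m}1/k}\int_0^{2\pi}
\exp\Bigl(-in\theta-2i\Im\sum_{k\le m}\frac{p_ke^{ik\theta}}k\Bigr)
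\frac{d\theta}{2\pi}.
\]
(With all the traces in the sum, the integrand would be the constant
$\det(-U)$.) When $\sigma$ is of order one, we prove that the traces,
conditioned on $\det(-U)=\omega$, have density
\[
\exp\bigl(2\Re(\bar\omega Z)-\sigma^2\bigr)+o(1)
\]
with respect to $\gamma$, the error being $o(1)$ in probability. Thus the whole
departure from Gaussian behavior is carried by one complex number.

The proof solves the loop equations approximately in the Gaussian model. The
linear system degenerates at Young diagrams with a column of length $n$. There we
pass to other diagrams which give the same character of $SU(n)$, and solve again;
$Z$ is what remains. We use Koike's universal characters \cite{Koike}, and our
decay estimates follow the idea of Combes and Thomas \cite{CT}. The passage from
integration by parts to a distance follows the Stein kernel method of \cite{LNP},
applied to random matrices in \cite{LLW,JL}. The integrand of $Z$ is a smoothed
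form of the first harmonic in Haldane's expansion \cite{Haldane} of a
one-dimensional particle density.

\section{Traces and universal characters}

We have $p_0=n$ and $p_{-k}=\bar p_k$; let $\ve_k$ be the sign of $k$. We work on
$G=\{U:\det(-U)=1\}$, with expectation $\E$ and $L^2$ norm $\|\cdot\|_G$.
Multiplication by a scalar carries $G$ to any other coset of $SU(n)$ and
preserves $\gamma$.

Until Section~\ref{sec:prof}, $n\to\infty$ and $\sigma$ stays in a compact subset
of $(0,\infty)$. Put $K=n/m$ and $\delta=1/100$. Constants $C,c$ may depend on
this compact set and on the constants in our hypotheses.

Let $\rho_N$ be the proportion of permutations of $N$ letters with no cycle
longer than $m$, so that $N\rho_N=\sum_{k=1}^m\rho_{N-k}$. It is known that
$\rho(N/m)\le\rho_N\le\rho((N+1)/(m+1))$ \cite{Ford}, and that
$-\rho'(u)/\rho(u)=\log(u\log u)+o(1)$ \cite[Ch.~III.5]{Ten}. Hence
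\[
K^K=n^{1+o(1)},\qquad C^K=n^{o(1)},\qquad
\rho_N=n^{-N/n+o(1)}\quad(N=O(n)).
\]
By the recurrence, $\sum_{0\le i<m}\rho_{N+i}=(N+m)\rho_{N+m}$, and each later
block of $m$ terms is at most $m/N$ times the one before. Thus
\begin{equation}\label{beta}
\beta_N:=\sum_{i\ge0}\rho_{N+i}\rho_i\sim\sigma^2(K\log K)^{(n-N)/m}
\qquad(|N-n|\le2m).
\end{equation}

Now regard the $p_k$, $k\ne0$, as indeterminates, and give polynomials in them
the inner product and norm of $L^2(\gamma)$. A polynomial is \emph{low} if it
involves only $p_k$ with $|k|\le m$; let $\Pi$ be the orthogonal projection onto
these. The operators
\[
a_k=|k|\,\partial/\partial p_k,\qquad c_k=p_k-a_{-k}
\]
are adjoint, and Wick products are given by $\wick{\prod p_{k_i}}=\prod c_{k_i}1$.
Put
\[
H_\pm=\sum_{\pm k>0}c_ka_k,\qquad H=H_++H_-,\qquad \Hh=\sum_{|k|>m}c_ka_k.
\]
We call the eigenvalues of $H_\pm$ \emph{weights}, and those of $H_+-H_-$
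\emph{charges}. We often use $\sum_k\|a_kf\|^2=\la Hf,f\ra$, and its dual.

Let $E(x)=\sum e_kx^k=\exp(-\sum_{k>0}p_kx^k/k)$, and for an integer sequence
$\lambda$ let $s_\lambda=\det(e_{\lambda_i-i+j})$. The polynomials
\[
S_{\lambda,\mu}=\wick{s_\lambda\bar s_\mu}
\]
indexed by pairs of partitions form an orthonormal basis, with weights
$|\lambda|,|\mu|$. We call $\max(\lambda_1,\mu_1)$ the \emph{depth}. Let $\chi_D$
project onto depth greater than $D$, and let $f^\flat$ be the part of $f$ of depth
less than $n/2$. By the Murnaghan--Nakayama rule \cite[Ch.~I]{Mac}, $c_k$ acts for
$k>0$ by adding $k$ to one of the numbers $\lambda_i-i$ in all possible ways, with
signs; for $k<0$ it acts on $\mu$. So $c_k$ raises the depth by between $0$ and
$|k|$, and $a_k$ lowers it likewise.

Finally, define
\[
V(z,y)=\wick{\exp\sum_{k\le m}\frac{\bar p_ky^k-p_kz^k}k},\qquad
V(z)=V(z,1/z)=\sum_NZ_Nz^N.
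\]
Then $Z=Z_n$ and $a_kZ_N=-\ve_kZ_{N-k}$ for $|k|\le m$. Moreover
\begin{equation}\label{ZN}
Z_N=\sum_{|\lambda|-|\mu|=N}u_\lambda w_\mu S_{\lambda,\mu},\qquad
\sum_{|\lambda|=M}u_\lambda^2=\sum_{|\mu|=M}w_\mu^2=\rho_M,
\end{equation}
where $u_\lambda$ and $w_\lambda$ are the coefficients of $s_\lambda$ in
$\exp(-\sum_{k\le m}p_k/k)$ and in its reciprocal. In particular
$\|Z_N\|^2=\beta_N$.

\begin{lem}\label{ev}
Consider polynomials as functions on $G$.
\begin{itemize}
\item[(a)] $S_{\lambda,\mu}=S_{(\lambda_2,\lambda_3,\dots),(n-\lambda_1,\mu_1,\mu_2,\dots)}$,
and similarly with $\lambda,\mu$ exchanged.
\item[(b)] The $S_{\lambda,\mu}$ of depth less than $n/2$ are orthonormal.
\item[(c)] Fix $\epsilon>0$. Each $S_{\lambda,\mu}$ is zero or, up to sign, an
irreducible character of $-U$. Among those with a given charge, weights $O(n)$
and depth at most $(1-\epsilon)n$, each character occurs $O(1)$ times. On their
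span, $\|f\|_G\le C\|f\|$.
\item[(d)] If $f$ has charge $0$ and weights at most $n$, then
$\E f=\la f,1\ra$. If $f$ is low, with charge $n$ and $H_-\le n/2$, then
$\E f=\la f,Z\ra$.
\end{itemize}
\end{lem}

\begin{proof}
Wick ordering multiplies $\prod_{i\le a}E(x_i)\prod_{j\le b}\bar E(y_j)$ by
$\prod(1-x_iy_j)$, and $\bar E(y)=y^nE(1/y)$ on $G$. Multiply also by the
Vandermonde determinants in $x$ and in $y$. Up to a signed monomial, the three
factors combine to the Vandermonde determinant in $(1/y,x)$. Comparing
coefficients gives Koike's formula
\[
S_{\lambda,\mu}=\det(e_{\nu_i-i+j}),\qquad
\nu=(n-\mu_b,\dots,n-\mu_1,\lambda_1,\dots,\lambda_a).
\]
This proves (a). If the depth is less than $n/2$, Jacobi--Trudi gives the
character with highest weight
$(\lambda'_1,\lambda'_2,\dots,0,\dots,-\mu'_2,-\mu'_1)$. Its entry in position
$\lceil n/2\rceil$ is zero, so no two of these agree on $SU(n)$. This proves (b).

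In general the determinant vanishes unless the sets
\[
\mathcal A=\{\lambda_i-i:i\ge1\},\qquad \mathcal B=\{n-1-\mu_j+j:j\ge1\}
\]
are disjoint. Sorting the rows then gives a character which, together with the
charge, determines $\mathcal A\cup\mathcal B$. In (c), the elements of the union
below $\epsilon n$ belong to $\mathcal A$, and those above $(1-\epsilon)n$ to
$\mathcal B$. By the bound on the weights, only $O(1)$ elements lie between. This
proves (c).

The first part of (d) is the moment identity of \cite{DS,DE}. In the second,
$\E S_{\lambda,\mu}\ne0$ requires $\mathcal A\cup\mathcal B$ to be the complement
of $\{-1,\dots,n-2\}$. Then $\mathcal B\subset[n-1,\infty)$, which forces
$\mu=(1^i)$ and $\lambda=(n+i)$, and sorting gives the sign $(-1)^i$. Since
$\sum(-x)^is_{(1^i)}=1/E(x)$, we have $\sum_i(-1)^i\Pi S_{(n+i),(1^i)}=Z$.
\end{proof}

The Frobenius map identifies polynomials of weights $(N_+,N_-)$ with class
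functions on $\fS_{N_+}\times\fS_{N_-}$. Up to sign, $s_\lambda$ becomes the
character of shape $\lambda'$, which has $\lambda_1$ rows. The operator $\Hh$
multiplies by the number of letters in cycles longer than $m$. We will use the
Jucys--Murphy elements $J_N=\sum_{i<N}(i\,N)$, whose eigenvalues in an irreducible
representation are contents of boxes of its diagram \cite{OV}.

\begin{lem}\label{depth}
Let $f$ have weights $O(n)$, and let $D\ge\epsilon n$ for a fixed $\epsilon>0$.
\begin{itemize}
\item[(a)] $\|\chi_Dc_l(1-\chi_D)f\|\le C\|f\|$ for $|l|\le m$.
\item[(b)] If $f=\chi_Df$, then $\la\Hh f,f\ra\ge cn\|f\|^2$.
\item[(c)] If $f$ is low, then $\|\chi_Df\|\le n^{-D/(2n)+o(1)}\|f\|$.
\end{itemize}
\end{lem}

\begin{proof}
The operator in (a) moves one of the $O(1)$ parts exceeding $D-m$ past $D$. Its
matrix thus has $O(1)$ nonzero entries, all $\pm1$, in each row and column.

For (b) we may fix the weights. The sum of the $3$-cycles in $\fS_N$ is
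$\sum_{i\le N}J_i^2-\binom N2$. So if $\Theta$ is the sum of the $3$-cycles of
both factors, then $\la\Theta f,f\ra\ge cn^3\|f\|^2$. Call a $3$-cycle $\tau$
\emph{ordinary} for a permutation $x$ if its letters lie in three distinct cycles
of $x$, each of length at most $m$. At most $Cn^2(\Hh(x)+m)$ of the $3$-cycles are
not ordinary for $x$. If $\tau$ is ordinary for $x$, then its letters lie in one
cycle of $x\tau$, so $\tau^{-1}$ is not ordinary for $x\tau$. Applying
Cauchy--Schwarz to the sum of $|f(x)f(x\tau)|$ therefore gives
\[
\la\Theta f,f\ra\le C\bigl(n^2\la(\Hh+m)f,f\ra\bigr)^{1/2}\bigl(n^3\|f\|^2\bigr)^{1/2}.
\]
As $m=o(n)$, this proves (b).

For (c), let $f_1$ be the part of $f$ with depth in $(D-m,D]$. Since $\Hh f=0$
and $H$ commutes with $\chi_D$,
\[
\la\Hh\chi_Df,\chi_Df\ra=\sum_{|l|\le m}\la c_la_lf_1,\chi_Df\ra
\le C\sqrt{mn}\,\|f_1\|\,\|\chi_Df\|
\]
by (a). So (b) gives $\|\chi_Df\|\le CK^{-1/2}\|\chi_{D-m}f\|$. Iterate this down
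to depth $\epsilon'n$, where $\epsilon'>0$ is arbitrary.
\end{proof}

\section{Loop equations}

A \emph{form} is a finitely supported family $v=(v_k)_{k\ne0}$ of polynomials,
with norm $\|v\|^2=\sum\|v_k\|^2$. It is \emph{short} if it is supported on
$|k|\le m$. In computing weights and charge, the index $k$ counts as one more
factor $p_k$, so $\nabla f=(a_kf)$ has the weights of $f$. Let $\cW$ be the space
of forms $\nabla f+g$ with $g$ short. It is graded by the weights.

Throughout, $\Phi$ is a smooth function of $p_1,\dots,p_m$. An \emph{operator}
will mean an expression
\[
R\Phi=R_0\Phi-\sum_{0<|l|\le m}R_l\,a_{-l}\Phi
\]
with polynomial coefficients. We write $R\equiv R'$ if $\E R\Phi=\E R'\Phi$ for
all $\Phi$. The weights of $R$ are those of $R_0$ and of the form $(R_l)$, and its
depth is that of its coefficients. We pair operators with pairs $(f,g)$, and use
the dual norms:
\[
\la R,(f,g)\ra=\la R_0,f\ra+\sum\la R_l,g_l\ra,
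\]
\[
\|R\|^2=n^{-1}\|R_0\|^2+\sum\|R_l\|^2,\qquad \|(f,g)\|^2=n\|f\|^2+\|g\|^2.
\]
For weights $O(n)$ we have $\|\nabla f+g\|\le C\|(f,g)\|$. Note that $c_j$ is an
operator for $|j|\le m$. It pairs with $(f,g)$ as
$\la\mathbf e_j,\nabla f+g\ra$, where $\mathbf e_j$ is the form with a single
entry $1$ at $j$. Put
\[
T_{lk}=\ve_k\ve_l\Bigl(p_{k-l}-\frac{p_kp_{-l}}n\Bigr),\qquad
B(v,v')=\sum_{k,l}\la T_{lk}v_k,v'_l\ra,\qquad \zeta v=\sum_k\ve_kp_kv_k.
\]

\begin{lem}\label{loop}
For each form $v$ there is an operator $\Lambda v\equiv0$ such that
$\la\Lambda v,(f,g)\ra=B(v,\nabla f+g)$.
\end{lem}

\begin{proof}
In terms of the eigenvalues $z_a$, let $\eta_k=\sum_az_a^{k+1}\partial/\partial z_a$,
so that $\eta_kp_l=lp_{k+l}$. For $k\ne0$ put
\[
L_k=q_k+\ve_k\eta_k,\qquad q_k=np_k+\sum p_lp_{k-l},
\]
the sum being over $l$ strictly between $0$ and $k$. Integration by parts against
Weyl's density shows that $L_kF$ and $\eta_0F$ have mean zero on $U(n)$ for every
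smooth class function $F$ (compare \cite{PV}). The map
$F\mapsto L_kF-\ve_k\eta_0(p_kF)/n$ commutes with multiplication by functions of
$\det U$, so its values also have mean zero on $G$. Taking $F=v_k\Phi$ and
summing, we obtain $\E R\Phi=0$ for
\begin{equation}\label{Lam}
R_0=\sum_kL_kv_k-\frac1n\eta_0\zeta v,\qquad R_l=\sum_kT_{lk}v_k.
\end{equation}
This is $\Lambda v$. To compute the pairing, sum over a large range of $l\neq0$
symmetric about $k/2$. Then $\sum\ve_lp_lp_{k-l}=\ve_kq_k$ and
$-\sum\ve_la_{-l}p_{k-l}=\eta_k$, whence $L_k=\sum_l\ve_k\ve_lc_lp_{k-l}$. Also
$\eta_0=H_+-H_-$ is self-adjoint and $\eta_0f=\zeta\nabla f$. Thus
$\la R_0,f\ra=B(v,\nabla f)$.
\end{proof}

\begin{lem}\label{B}
On forms in $\cW$ with weights $O(n)$,
\[
B(v,v')=\la(n+A)v,v'\ra+B_1(v,v'),
\]
where $A$ is self-adjoint on the space of all forms and preserves weights, and
the following hold.
\begin{itemize}
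\item[(a)] $|B_1(v,v')|\le C\sqrt{mn}\,\|v\|\|v'\|$. It vanishes if $v,v'$ have
different charges, or values of $H_+$ more than $m$ apart.
\item[(b)] $|A|\le\max(H_+,H_-)$, and $\|Ag\|\le C\sqrt{mn}\,\|g\|$ for short $g$.
If $(f,g)$ has depth at most $D$, then $\nabla f+g$ lies in the spectral subspace
$A\ge-D-m$.
\item[(c)] $B(\nabla f,\nabla f')$ is diagonal in the basis $S_{\lambda,\mu}$. If
the depths of $(f,g)$ and $(f',g')$ are more than $2m$ apart, then
$B(\nabla f+g,\nabla f'+g')=0$.
\end{itemize}
\end{lem}

\begin{proof}
Since $p_{k-l}=c_{k-l}+a_{l-k}$ for $k\ne l$,
\[
B(v,v')=n\la v,v'\ra+\la Mv,v'\ra+\la v,Mv'\ra-n^{-1}\la\zeta v,\zeta v'\ra,
\]
where $(Mv)_l=\sum_{k\ne l}\ve_k\ve_la_{l-k}v_k$. Write $M=M_0+M_1$, where $M_0$
has the terms in which $k$ and $l-k$ have the same sign. Set $A=M_0+M_0^*$, and
let $B_1$ contain the terms with $M_1$ and $\zeta$.

If $v=\nabla f+g$, then $v_k=a_kf$ for $|k|>m$. So the terms $k$ and $l-k$ of
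$(M_1v)_l$ cancel when both exceed $m$ in absolute value. At most $2m$ terms
remain for each $l$, and each lowers both weights by $\min(|k|,|l-k|)\le m$. Hence
\[
\|M_1v\|^2\le2m\sum_{i,k}\|a_iv_k\|^2\le Cmn\|v\|^2.
\]
In the same way $\zeta v=\sum\ve_kc_kv_k+\sum_{|k|\le m}\ve_ka_{-k}v_k$ has norm at
most $C\sqrt{mn}\|v\|$, and lowers the weights by between $0$ and $m$. This proves
(a). The same use of Cauchy--Schwarz bounds $M_0$ on short forms; since $M_0^*$
preserves short forms, it also bounds $Ag$.

The operator $A$ preserves the sign of the index, so consider forms supported on
$k>0$ with $H_+=N$; the variables of negative index are spectators. Associate to
$v$ the function on $\fS_N$ whose value is $v_k(x)$ at a permutation consisting of
a $k$-cycle through the letter $N$ and a permutation $x$ of the other letters.
This is an isometry up to a scalar, and it takes $\nabla f$ to $f$. Multiplication
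by $(i\,N)$ either cuts the cycle through $N$ or joins it to another cycle. These
two cases give $M_0$ and $M_0^*$, so $A$ is multiplication by $J_N$. If $g_l$ has
shape $\alpha$, the associated function is a combination of conjugates of $g_l$
times an $l$-cycle. It therefore involves only shapes containing $\alpha$, and
these have at most $l$ more rows. Now (b) follows from the eigenvalues of $J_N$.

As $M_1\nabla=0$, the operator $\Delta=\sum L_ka_k$ satisfies
$\la\Delta f,f'\ra=\la(n+A)\nabla f,\nabla f'\ra$. It is diagonal because $J_N$
preserves isotypic components, and $\zeta\nabla=\eta_0$ is diagonal too. Direct
computation gives $[\Delta,p_l]=|l|(2L_l-q_l)$, so $L_l$ changes the depth by at
most $|l|$. The remaining terms of $B$ are multiplications by $p_{k-l}$, $p_k$ and
$p_kp_{-l}$ with $|k|,|l|\le m$. This proves (c).
\end{proof}

\section{Two reductions}

The first reduction moves $c_j$ out to weight almost $n$. It uses only $m=o(n)$,
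and not the assumption on $\sigma$.

\begin{lem}\label{first}
For $0<|j|\le m$ we have $c_j\equiv R$, where $R$ has charge $j$, weights at most
$(1-\delta)n+2m$, and $\|R\|\le(C/K)^{(1-\delta)K/2-1}$.
\end{lem}

\begin{proof}
Let $N=\lfloor(1-\delta)n\rfloor$. On the subspace of $\cW$ with charge $j$ and
$H_+\le N$, Lemma~\ref{B} gives $B\ge\delta n/2$. So this subspace contains a form
$v$, with $\|v\|\le C/n$, such that $B(v,v')=\la\mathbf e_j,v'\ra$ for all $v'$ in
it. Let $v_{>t}$ be the part of $v$ with $H_+>t$. For $t\ge m$, the choice
$v'=v_{>t}$ gives $B(v_{>t},v_{>t})=-B_1(v-v_{>t},v_{>t})$, and thus
\begin{equation}\label{decay}
\|v_{>t}\|\le CK^{-1/2}\|v_{>t-m}\|.
\end{equation}
Put $R=c_j-\Lambda v$. Its pairing with $(f,g)$ is $-B_1(v_{>N-m},v'_{>N})$, where
$v'=\nabla f+g$. So $R$ has $H_+\le N+m$ and
$\|R\|\le C\sqrt{mn}\|v_{>N-m}\|$. Now iterate \eqref{decay}.
\end{proof}

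The second reduction allows larger weights, provided the depth is not too large.
It replaces an operator by multiplication by the flat part of the low polynomial
\[
\pi R=\Pi\Bigl(R_0-\sum_lc_lR_l\Bigr).
\]

\begin{lem}\label{second}
Let $R$ have a single charge, weights at most $2n$, and depth at most $2n/3$. Then
$R\equiv(\pi R)^\flat+R'$, where $R'$ has the same charge, weights $O(n)$, depth
at most $0.9n$, and $\|R'\|\le n^{-1/24+o(1)}\|R\|$.
\end{lem}

\begin{proof}
Take $\|R\|=1$, so that $\|\pi R\|\le C\sqrt n$. If $\nabla f+g=0$, then $f$ is
low and $R-\pi R$ pairs to zero with $(f,g)$. Hence
$\ell(\nabla f+g)=\la R-\pi R,(f,g)\ra$ is well defined on $\cW$. Each $v\in\cW$
has a representation with $\Pi f=0$. For it, $m\|f\|^2\le\la\Hh f,f\ra\le\|v\|^2$,
and so $\|(f,g)\|\le C\sqrt K\|v\|$.

Let $Q=\max(-A-0.9n,0)$ and $B_Q(v,v')=B(v,v')+\la Qv,v'\ra$. On forms in $\cW$
with the given charge and $H_+\le3n$, we have $B_Q\ge n/20$. Solve
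$B_Q(v,\cdot)=\ell$ in this space, and write $v=\nabla f+g$ with $\Pi f=0$. Then
$\|(f,g)\|\le n^{-1+o(1)}$. Since $Q$ preserves weights, \eqref{decay} holds for
$t\ge2n$, and so
\begin{equation}\label{edge}
\|v_{>3n-m}\|\le n^{-3/2+o(1)}.
\end{equation}

Next we prove decay in the depth. For $2n/3\le D\le5n/6$, put
\[
v_D=\nabla\chi_Df+\chi_Dg,\qquad b_D=\|(\chi_Df,\chi_Dg)\|.
\]
Lemma~\ref{depth}(b) gives $n\|\chi_Df\|^2\le C\|v_D\|^2$, and hence
$b_D\le C\|v_D\|$. Lemma~\ref{B}(b) gives $Q(v-v_D)=0$. Therefore
\[
cnb_D^2\le B_Q(v_D,v_D)=\ell(v_D)-B(v-v_D,v_D).
\]
Here $\ell(v_D)=-\la\pi R,\chi_Df\ra$, which has modulus at most
$n^{-1/3+o(1)}b_D$ by Lemma~\ref{depth}(c).

In the last term, only the part $(f_1,g_1)$ of $(f,g)$ with depth in $(D-2m,D]$
contributes, and $B(\nabla f_1,\nabla\chi_Df)=0$, by Lemma~\ref{B}(c). The other
three pairings involve a short form. By Lemma~\ref{B}(a,b), we may replace $B$ in
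them by $n$ times the inner product, with error $O(\sqrt{mn}\,b_{D-2m}b_D)$. Since
$a_l$ does not raise the depth, only $n\sum_l\la c_l(g_1)_l,\chi_Df\ra$ survives.
Lemma~\ref{depth}(a) bounds this by $Cn\sqrt m\|g_1\|\|\chi_Df\|$, which is of the
same order as the error. Thus
\[
b_D\le CK^{-1/2}b_{D-2m}+n^{-4/3+o(1)}.
\]
Fix $D=5n/6$ from now on. After $K/12+O(1)$ steps we find
$b_D\le n^{-1-1/24+o(1)}$.

Set $R'=R-(1-\chi_{D+2m})\pi R-\Lambda(v-v_D)$, which has depth at most $D+2m$.
Pair it with $(f',g')$ of norm $1$ and at most this depth, and put
$v'=\nabla f'+g'$. Then $Qv'=0$, so the pairing is
\[
\ell(v')-B_Q(v,v')+B(v_D,v')=-B_1(v_{>3n-m},v'_{>3n})+O(nb_D).
\]
By \eqref{edge}, this is at most $n^{-1/24+o(1)}$. Finally, Lemma~\ref{depth}(c)
lets us absorb into $R'$ the part of $\pi R$ with depth between $n/2$ and $D+2m$.
\end{proof}

\section{Integration by parts for the traces}

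Put $\Psi=Z+\bar Z$. If the traces had density proportional to $e^\Psi$ with
respect to $\gamma$, then $c_j$ would be equivalent to multiplication by
$a_{-j}\Psi=\ve_j(Z_{n+j}-\bar Z_{n-j})$. We show that this is nearly so. Let
$Z_N^t$ be the part of \eqref{ZN} with $|\mu|\le\delta n$, and abbreviate
$(Z_N^t)^\flat$ to $Z_N^\flat$. For $|N-n|\le m$,
\begin{equation}\label{tail}
\|Z_N-Z_N^t\|^2=\sum_{i>\delta n}\rho_{N+i}\rho_i\le n^{-2\delta+o(1)}.
\end{equation}

\begin{thm}\label{score}
For $0<|j|\le m$,
\[
c_j\equiv\ve_j\bigl(Z_{n+j}^\flat-\overline{Z_{n-j}^\flat}\bigr)+R^j,\qquad
n^{-1}\|R^j_0\|_G^2+\sum_l\|R_l^j\|_G^2\le n^{-1-2\delta+o(1)}.
\]
\end{thm}

\begin{proof}
The operator of Lemma~\ref{first} has norm at most $n^{-1/2+\delta/2+o(1)}$.
Expand its coefficients in the $S_{\lambda,\mu}$, and discard terms which vanish
on $G$. Apply Lemma~\ref{ev}(a) to each term with $\lambda_1>2n/3$, and then its
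mirror image to each resulting term with $\mu_1>2n/3$. The values on $G$ are
unchanged, and by Lemma~\ref{ev}(c) the norm grows by a bounded factor. The depth
is now at most $2n/3$, and there are three parts:
\begin{itemize}
\item charge $j$, with weights at most $(1-\delta)n+2m$;
\item charge $j+n$, with $H_-\le0.4n$;
\item charge $j-n$, with $H_+\le0.4n$.
\end{itemize}
Applying Lemma~\ref{second} to each, we get
\begin{equation}\label{Y}
c_j\equiv Y^\flat+R',\qquad Y=Y_0+Y_++Y_-,\qquad\|R'\|\le n^{-1/2-1/30}.
\end{equation}
Here $Y_0,Y_+,Y_-$ are low, have the charges and weights just listed, and have
norm at most $n^{\delta/2+o(1)}$. Lemma~\ref{ev}(c) applies to $R'$. It remains to
identify $Y$, which we do by testing \eqref{Y} on polynomials.

First take $\Phi=\bar Y_0$. The left side has mean zero by Lemma~\ref{ev}(d), and
$R'$ contributes $O(n^{-1/30}\|Y_0\|)$. By Lemmas~\ref{ev}(b,c) and
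\ref{depth}(c), $\E Y^\flat\bar Y_0=\|Y_0\|^2+O(n^{-1/5}\|Y_0\|)$. Hence
$\|Y_0\|\le Cn^{-1/30}$.

Next take $\Phi=\bar\psi$, where $\psi$ is low, with norm $1$, charge $j+n$ and
$H_-\le0.4n$. Write $\psi=\psi^\flat+\psi_1+\psi_2$ with
$\psi_2=\chi_{(1-\delta)n}\psi$. As before, $\|\psi_1\|_G\le n^{-1/4+o(1)}$.
Lemma~\ref{ev}(a) turns each term of $\psi_2$ into a term of charge $j$ and
weights less than $n/2$, and at most $2n$ terms have the same image. So $\psi_2$
is orthogonal on $G$ to $Y_\pm^\flat$, and
\[
\|\psi_2\|_G\le\sqrt{2n}\,\|\psi_2\|\le n^{\delta/2+o(1)}
\]
by Lemma~\ref{depth}(c). The same argument gives
$\|a_l\psi\|_G\le n^{\delta/2+o(1)}\|a_l\psi\|$. The right side of \eqref{Y}
therefore has mean $\la Y_+,\psi\ra+O(n^{-1/40})$. By Lemma~\ref{ev}(d), the left
side has mean $\la Z,c_{-j}\psi\ra=\la a_{-j}Z,\psi\ra$.

Thus $Y_+$ is within $O(n^{-1/40})$ of the part of $\ve_jZ_{n+j}$ with
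$H_-\le0.4n$. The conjugate argument identifies $Y_-$. The theorem follows from
\eqref{tail} and Lemma~\ref{ev}(b).
\end{proof}

We still have to compare $Z_N^\flat$ with $Z_N$ on $G$. For a real linear
combination $\xi$ of the real and imaginary parts of $p_1,p_2,\dots$, we have
\cite[Lemma 2.3]{JL}
\begin{equation}\label{sub}
\E_{U(n)}e^\xi\le\E_\gamma e^\xi.
\end{equation}
Functions invariant under scalars have the same mean on $G$ as on $U(n)$. Put
$r=K^{1/(2m)}$. Then $r^{2n}=n^{1+o(1)}$, and $\sum_{k\le m}(r^{2k}-1)/k\le K$ by
convexity. For $|z|=|y|=r$,
\[
\|V(z,y)\|^2=\exp\sum_{k\le m}\frac{2r^{2k}}k,\qquad
|V(z)|=\exp\sum_{k\le m}\frac{1-(r^k-r^{-k})\Re(p_kz^k/r^k)}k.
\]
It follows that, under $\gamma$ or any law satisfying \eqref{sub},
\begin{equation}\label{V}
\|V(z,y)\|_{L^2}\le n^{1+o(1)},\qquad\|V(z)\|_{L^4}\le n^{1+o(1)}.
\end{equation}

\begin{lem}\label{flat}
$\sum_{|N-n|\le m}\|Z_N-Z_N^\flat\|_G^2\le n^{1-2\delta+o(1)}$.
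\end{lem}

\begin{proof}
The sum $\sum_N(Z_N-Z_N^t)z^N$ is the average over $|t|=r^2$ of $V(z,t/z)$ times
$\sum_{i>\delta n}t^{-i}$. This kernel has $L^1$ norm at most $n^{-\delta+o(1)}$.
Parseval's identity on $|z|=r$ and \eqref{V} give the stated bound for
$Z_N-Z_N^t$. The terms of $Z_N^t$ with $n/2\le\lambda_1\le(1-\delta)n$ have norm at
most $n^{-1/4+o(1)}$ on $G$, by Lemmas~\ref{ev}(c) and \ref{depth}(c). Let $f_N$
be the sum of the terms with $\lambda_1>(1-\delta)n$.

Put $\alpha_d=\sum_{\lambda_1=d}u_\lambda^2$. We use Lemma~\ref{depth}(c) for
$|\lambda|\le3n$, and \eqref{ZN} alone for larger $|\lambda|$, to get
\begin{equation}\label{al}
\sum_{d>(1-\delta)n}\alpha_d\le n^{-1+2\delta+o(1)}.
\end{equation}
By orthogonality of characters (this is Gessel's identity \cite{Gessel}),
\[
t_d:=\alpha_0+\dots+\alpha_d=\E_{U(d)}\Bigl|\exp\Bigl(-\sum_{k\le m}p_k/k\Bigr)\Bigr|^2
\]
is the $d$th Toeplitz determinant of a positive weight. The ratio $t_d/t_{d-1}$ is
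the squared norm of a monic orthogonal polynomial, so it is nonincreasing. Since
$\alpha_d=t_{d-1}(t_d/t_{d-1}-1)$ and $t_d\ge1$, \eqref{al} shows that
$\alpha_d\le2\alpha_{d'}$ for $d\ge d'>(1-\delta)n$. Averaging over $d'\le n$ gives
$\alpha_d\le n^{-2+2\delta+o(1)}$ for $d>n$.

Now apply Lemma~\ref{ev}(a) to $f_N$. The resulting terms have depth less than
$n/2$. Suppose that $(n-\lambda_1,\mu)$ sorts to the partition $\nu$; then
$n-\lambda_1=\nu_i-i+1$ for some $i$. So at most $\sqrt n+1$ terms with
$\lambda_1\le n$ have the same image. For $\lambda_1>n$ the multiplicity is at most
$n$, but the term vanishes unless $n-\lambda_1$ is one of the at most $\sqrt n$
negative integers not of the form $\mu_i-i$. As $\sum w_\mu^2\le Cn$,
\[
\sum_N\|f_N\|_G^2\le Cn\Bigl(\sqrt n\sum_{d>(1-\delta)n}\alpha_d
+n\sqrt n\max_{d>n}\alpha_d\Bigr)\le n^{1/2+2\delta+o(1)}.\qedhere
\]
\end{proof}

\section{The density of the traces}

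Let $X\in\mathbb R^{2m}$ list the real and imaginary parts of $\sqrt{2/k}\,p_k$,
so that $\gamma$ becomes the standard Gaussian measure. In this section $\nabla$
is the usual gradient; thus $|\nabla f|^2=\sum_{0<|k|\le m}|a_kf|^2/|k|$. Put
$m'=\lfloor m\exp(-(\log n)^{3/4})\rfloor$, and split vectors as $x=(x',x'')$
according as $k\le m'$ or $k>m'$.

\begin{lem}\label{clt}
Under $\gamma$, the law of $\Psi$ is within $n^{-1/5+o(1)}$ of $N(0,2\beta_n)$ in
total variation. Its conditional law given $x'$ is, on average over $x'$, within
$Cm'/m$ of the same law.
\end{lem}

\begin{proof}
Since $Z$ has charge $n$, we have $nZ=\sum_k\ve_kc_ka_kZ$. Integrating by parts,
and using $\sum_k\ve_k(a_kZ)(a_{-k}Z)=0$, we obtain
\[
\E_\gamma\Psi f(\Psi)=2\E_\gamma\Gamma f'(\Psi),\qquad
\Gamma=\frac1n\sum_{k=1}^m\bigl(|Z_{n-k}|^2-|Z_{n+k}|^2\bigr).
\]
In particular $\E_\gamma\Gamma=\beta_n$. For an interval $I$,
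\[
a_l\sum_{N\in I}|Z_N|^2=\ve_l\sum_{N\in I}(Z_N\bar Z_{N+l}-Z_{N-l}\bar Z_N).
\]
This telescopes to at most $2|l|$ terms, so $\E_\gamma|a_l\Gamma|\le|l|n^{-1+o(1)}$.

We need a second bound for large $l$. For $I\subset I_*=[n-2m,n+2m]$, let
$V_I(z)=\sum_{N\in I}Z_Nz^N$ on $|z|=1$. This is the convolution of $V(rz)$ with a
kernel of $L^1$ norm at most $n^{-1/2+o(1)}$, so $\|V_I(z)\|_{L^4}\le n^{1/2+o(1)}$
by \eqref{V}. The two sums above are Fourier coefficients of $V_I\bar V_{I_*}$ and
its conjugate. Parseval's identity then gives
$\E_\gamma\sum_l|a_l\Gamma|^2\le n^{o(1)}$. Splitting at $|l|=n^{2/5}$, we find
$\E_\gamma|\nabla\Gamma|\le n^{-1/5+o(1)}$. The Gaussian inequality \cite{Pisier}
\begin{equation}\label{L1}
\E_\gamma|f-\E_\gamma f|\le C\,\E_\gamma|\nabla f|
\end{equation}
gives the same bound for $\E_\gamma|\Gamma-\beta_n|$. Stein's lemma
\cite[Ch.~2]{CGS} now proves the first claim.

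For the second, keep only the terms with $|k|>m'$ in the formulas for $Z$ and
$\Gamma$, and integrate over $x''$ alone. By \eqref{beta}, the omitted terms of
$\Gamma$ have $L^1$ norm $O(m'/n)$. Those of $Z$ have squared $L^2$ norm at most
\[
n^{-2}\Bigl(\sum_{|k|\le m'}|k|\beta_{n-k}+\sum_{|k|,|l|\le m'}\beta_{n-k-l}\Bigr)
=O((m'/n)^2).\qedhere
\]
\end{proof}

Now let $U$ be uniform on $G$. Dividing the identity of Theorem~\ref{score} by
$\sqrt{|j|}$ and passing to real coordinates gives a random vector $y$ and a
random matrix $M$ such that
\begin{equation}\label{stein}
\E[X\cdot\Phi(X)-\operatorname{div}\Phi(X)]=\E[y\cdot\Phi(X)+\Tr(M\nabla\Phi(X))]
\end{equation}
for all smooth vector fields $\Phi$. In complex coordinates the entries of $M$ are
$-\sqrt{|l/j|}\,R^j_l$. With the Hilbert--Schmidt norm on matrices,
Theorem~\ref{score}, Lemma~\ref{flat} and \eqref{beta} give
\begin{equation}\label{yM}
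\begin{gathered}
\E\|M\|^2+\E|y''-\nabla''\Psi(X)|^2\le n^{-2\delta+o(1)},\\
\E|y|^2\le n^{o(1)},\qquad \E|y''|^2\le C\bigl(K+\log(m/m')\bigr)=o(\log n).
\end{gathered}
\end{equation}
The last bound also holds for $\E_\gamma|\nabla''\Psi|^2$. Let
$X_\tau=e^{-\tau}X+\sqrt{1-e^{-2\tau}}\,\xi$, where $\xi$ is an independent
standard Gaussian vector, and let $P_\tau$ be the corresponding semigroup.

\begin{lem}\label{smooth}
If \eqref{stein} holds for $X$, or for $X'$, then for $1/n\le\tau\le\infty$ the
total variation distance between that vector and its smoothing at time $\tau$ is
at most
\[
C\min(1,\sqrt\tau)\,\E|y|+C\log n\,\E\|M\|+o(1).
\]
\end{lem}

\begin{proof}
For $0\le f\le1$, the derivative of $\E P_tf(X)$ is minus the left side of
\eqref{stein} with $\Phi=\nabla P_tf$. Gaussian integration by parts gives
$|\nabla P_tf|\le(e^{2t}-1)^{-1/2}$ and
$\|\nabla^2P_tf\|\le\sqrt2(e^{2t}-1)^{-1}$. Integrating, we get the stated bound
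between times $\tau_0=n^{-C_0}$ and $\tau$, for any fixed $C_0\ge1$. It remains to
show that $X$ is within $o(1)$ of $X_{\tau_0}$.

Up to signs, $T=(T_{lk})_{0<|k|,|l|\le m}$ is a Schur complement of the Toeplitz
matrix $(p_{k-l})_{|k|,|l|\le m}$. Its least eigenvalue is thus at least
$n-\sup_\theta|\sum_{0<|k|\le2m}p_ke^{ik\theta}|$. By \eqref{sub} and a union bound
over a grid, this exceeds $n/2$ with probability $1-O(n^Ce^{-cK^2})=1-o(1)$. Let
$\kappa\in[0,1]$ be a $1$-Lipschitz function of the least eigenvalue, equal to $1$
above $n/2$ and to $0$ below $n/4$. Formula \eqref{Lam} is valid for Lipschitz
$v$, and $v=\kappa T^{-1}\mathbf e_j$ gives
$|\E\kappa\,a_{-j}\Phi|\le n^C\sup|\Phi|$. As $|X|\le n^C$, the derivative of
$\E\kappa P_tf(X)$ is $O(n^Ct^{-1/2})$. Take $C_0$ large.
\end{proof}

Since $T$ is invertible when the eigenvalues of $U$ are distinct, $X$ has a
density $h$ with respect to $\gamma$. Our main result identifies it.

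\begin{thm}\label{main}
Let $n\to\infty$, with $\sigma^2=n\rho(1+n/m)$ in a compact subset of
$(0,\infty)$. Then
\[
h-\exp(Z+\bar Z-\sigma^2)\to0
\]
in $\gamma$-probability. Under $\gamma$, the variable $Z/\sigma$ converges in law
to a standard complex Gaussian, and the densities $h$ are uniformly integrable.
\end{thm}

\begin{proof}
Take $\tau=n^{-\delta}$, and let $h_\tau$ be the density of $X_\tau$. By
Lemma~\ref{smooth} and \eqref{yM}, $h-h_\tau\to0$ in $L^1(\gamma)$. Next apply
Lemma~\ref{first} with $m'$ in place of $m$. With Lemma~\ref{ev}(c), it gives
\eqref{stein} for $X'$ with $y$ and $M$ of $L^2$ norm $O(1/n)$. By
Lemma~\ref{smooth}, $X'$ and hence $X'_\tau$ are within $o(1)$ of Gaussian. So it
suffices to treat the conditional density $g$ of $X''_\tau$ given $X'_\tau=x'$.

Applying \eqref{stein} to $P_\tau\Phi$ and integrating by parts in $\xi$ gives
\[
\nabla\log h_\tau(X_\tau)=
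\E\bigl[e^{-\tau}y+e^{-\tau}(e^{2\tau}-1)^{-1/2}M\xi\bigm|X_\tau\bigr].
\]
We also need to compare $\nabla''\Psi$ at $X$ and at $X_\tau$. For $U\in U(n)$,
both vectors satisfy \eqref{sub}, and for $|z|=r$ the two values of $\log V(z)$
differ by at most $\sqrt\tau\,n^{o(1)}$ in $L^4$. By \eqref{V}, H\"older's
inequality and Parseval's identity,
\[
\E\sum_{|N-n|\le m}|Z_N(X_\tau)-Z_N(X)|^2\le\tau n^{1+o(1)}.
\]
Together with \eqref{yM}, these give
\[
\E|\nabla''(\log h_\tau-\Psi)(X_\tau)|^2\le n^{-\delta+o(1)},\qquad
\E|\nabla''\log h_\tau(X_\tau)|^2=o(\log n).
\]

Put $t=(\log n)^{2/3}$. From here on, fix $x'$ and take gradients and Gaussian
integrals in $x''$. We use Markov's inequality, Lemma~\ref{clt}, and the Gaussian
logarithmic Sobolev inequality \cite{Gross}
$\int g\log g\le\frac12\int g|\nabla\log g|^2$. Outside a set of $x'$ of
probability $o(1)$, they yield
\[
\int g\,|\nabla(\log g-\Psi)|\le n^{-\delta/4},\qquad\int g\log g=o(\log n),
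\]
\[
\int|\nabla\Psi|^2\le\log n,\qquad\gamma(|\Psi|>t)\le n^{-1/6},\qquad
\int_{|\Psi|\le t}e^\Psi=e^{\beta_n}+o(1).
\]
For the last of these, note that $e^tm'/m\to0$.

Let $\kappa$ be the piecewise linear function equal to $1$ on $[-t,t]$ and to $0$
outside $[-t-1,t+1]$, and put $f=\kappa(\Psi)\min(ge^{-\Psi},n^\delta)$. Then
\[
\int|\nabla f|\le e^{t+1}n^{-\delta/4}+n^{\delta-1/12}\sqrt{\log n}\le n^{-\delta/5}.
\]
Let $\bar f$ be the mean of $f$. By \eqref{L1}, we have $|\Psi|\le t$ and
$|f-\bar f|\le n^{-\delta/10}$ outside a set $\mathcal E$ with
$\gamma(\mathcal E)\le Cn^{-\delta/10}$. As $\int g=1$, it follows that
$\bar f<n^\delta/2$. Hence
\[
g=e^\Psi\bigl(\bar f+O(n^{-\delta/10})\bigr)\quad\text{outside }\mathcal E.
\]
The entropy inequality shows that $\mathcal E$ is also negligible for $g$:
\[
\int_{\mathcal E}g\le\frac{\log2+\int g\log g}{\log(1/\gamma(\mathcal E))}=o(1).
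\]
Integrating $g$ over the complement of $\mathcal E$, we conclude that
$\bar f=e^{-\beta_n}+o(1)$. Since $\beta_n\sim\sigma^2$, this proves the first
assertion.

The law of $Z$ under $\gamma$ is rotation invariant, so Lemma~\ref{clt} gives the
second. Along a subsequence on which $\sigma$ converges, $h$ therefore converges
in law to a lognormal variable of mean $1$. As $h\ge0$ and $\int h\,d\gamma=1$, it
is uniformly integrable.
\end{proof}

\section{Limit profiles}\label{sec:prof}

\begin{cor}
Put $\sigma^2=n\rho(1+n/m)$. As $n\to\infty$, uniformly in $m\ge1$,
\begin{align*}
d_{SU}(n,m)&=\erf(\sigma/2)+o(1),\\
d_{U}(n,m)&=\frac12\int_0^\infty
 \bigl|e^{-\sigma^2}I_0(2\sigma\sqrt t)-1\bigr|e^{-t}\,dt+o(1).
\end{align*}
\end{cor}

\begin{proof}
Suppose first that $\sigma$ converges in $(0,\infty)$. By Theorem~\ref{main},
$d_{SU}=\int(1-h)_+\,d\gamma$ tends to the distance between $N(0,2\sigma^2)$ and
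$N(2\sigma^2,2\sigma^2)$, which is $\erf(\sigma/2)$.

A uniform element of $U(n)$ is $e^{i\theta}$ times a uniform element of $G$, and
this scalar multiplies both $Z$ and the determinant by $e^{in\theta}$. The density
for $U(n)$ is thus the average of the rotations of $h$. By uniform integrability,
it equals $e^{-\sigma^2}I_0(2|Z|)+o(1)$ in probability. Since $|Z|^2/\sigma^2$ is
asymptotically exponential, the second formula follows.

Both distances are nondecreasing in $m$, and both profiles tend to $0$ as
$\sigma\to0$ and to $1$ as $\sigma\to\infty$. Every value in $(0,\infty)$ is the
limit of $\sigma$ for some sequence $m(n)$. Comparison with these sequences
settles the cases $\sigma\to0$ and $\sigma\to\infty$, and uniformity follows by
passing to subsequences.
\end{proof}

\begin{cor}
Let $U$ be uniform in $U(n)$, with $\sigma$ as in Theorem~\ref{main}. With
probability tending to $1$, the conditional law of $\omega=\det(-U)$ given
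$p_1,\dots,p_m$ is within $o(1)$ in total variation of the law on the unit circle
with density $\exp(2\Re(\bar\omega Z))/I_0(2|Z|)$.
\end{cor}

\begin{proof}
By the same rotation, the joint density of $\omega$ and the traces is
$\exp(2\Re(\bar\omega Z)-\sigma^2)+o(1)$ in probability, and it is uniformly
integrable. Apply Bayes' formula.
\end{proof}

\begin{rem}
Let $m_*$ be the real solution of $\rho(1+n/m_*)=1/n$; the asymptotics of $\rho$
give $m_*=(n/\log n)(\log\log n-1+o(1))$. If $m=m_*(1+x/\log n)$, then
$\sigma^2\to e^x$. The transition therefore has width $m_*/\log n$, and the two
groups cross it along different curves:
\[
\begin{array}{c|cccc}
\sigma^2&\to0&1/4&1&4\\ \hline
SU(n)&\sigma/\sqrt\pi&0.28&0.52&0.84\\
U(n)&\sigma^2/e&0.09&0.29&0.72
\end{array}
\]
The first column describes the limiting functions only. We have not determined the
rate at which the distance vanishes far below the window, and we have not treated
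the orthogonal and symplectic groups.
\end{rem}

\end{document}
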